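\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}

\title[Anchored isoperimetry and heat kernel decay]{Anchored isoperimetry, heat kernel decay and $L^p$-parabolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a Riemannian manifold of bounded geometry, or a graph of bounded degree, we assume a $d$-dimensional isoperimetric inequality only for the connected sets that contain one point $o$. We prove that it implies the heat kernel bound $p_t(o,o)\leq Ct^{-d/2}$. This answers a question originating in the work of Benjamini, Lyons and Schramm. For $d>3$ we also estimate the $L^q$ norm of $p_t(o,\cdot)$: it decays at the Euclidean rate when $q<d(d-1)/(d-2)$, and it may decay more slowly for larger $q$. We deduce a condition for the Riesz $(\alpha,p)$-capacities to be non-trivial, which for $\alpha=2$ means that the manifold is not $L^p$-parabolic. The condition is optimal for every integer $d\geq4$ and every $1<p<\infty$.
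\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete Riemannian manifold $M$ is \emph{parabolic} when it has no positive Green function. There are two classical geometric tests for this property (see \cite{G99}): slow volume growth forces it, and a strong enough isoperimetric inequality rules it out. Both tests look at $M$ from a single point $o$. The first involves only the balls centered at $o$. The second needs only the connected domains containing $o$, because the superlevel sets of the Green function $g(o,\cdot)$ are of this kind.

A. Grigor'yan, L.F. Pessoa and A.G. Setti \cite{GPS} placed parabolicity at one end of a scale of properties defined by nonlinear capacities. Let $P_t$ be the heat semigroup of $M$ and $p_t(x,y)$ its kernel. As in \cite{AH}, for $\alpha>0$, $1<p<\infty$ and a compact set $K$, put
\begin{equation}\label{cap}
\begin{gathered}
G_\alpha f=\frac1{\Gamma(\alpha/2)}\int_0^\infty t^{\alpha/2-1}P_tf\,dt,\\
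C_{\alpha,p}(K)=\inf\big\{\|f\|_p^p\colon f\geq0,\ G_\alpha f\geq1\text{ on }K\big\}.
\end{gathered}
\end{equation}
The manifold is \emph{$L^p$-parabolic} if $C_{2,p}$ vanishes identically. By \cite{GPS}, this happens exactly when $g(o,\cdot)$ is not in $L^q$ at infinity, where $q=p/(p-1)$, and for $p=2$ it is the biparabolicity of \cite{FG}. For $p\leq2$, the same paper derives $L^p$-parabolicity from the volume growth at one point, using the lower bound for $p_t(o,o)$ of \cite{CG}. Its geometric criteria in the opposite direction concern model manifolds and manifolds of non-negative Ricci curvature.

This paper deals with the opposite direction in general, and its main subject is the corresponding \emph{upper} bound for $p_t(o,o)$. It is classical that a $d$-dimensional isoperimetric inequality valid for all sets gives $p_t(x,y)\leq Ct^{-d/2}$ (see \cite{Var,CF,G94}). We assume instead the \emph{anchored} inequality
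\begin{equation}\label{anchored}
\mu(\partial_1\Omega)\geq c\,\mu(\Omega)^{1-1/d}\quad\text{for all bounded connected open }\Omega\ni o,
\end{equation}
where $\mu$ is the Riemannian measure and $\partial_1\Omega$ is the unit neighborhood of $\partial\Omega$. On a graph the hypothesis reads $|\partial S|\geq c|S|^{1-1/d}$ for all finite connected $S\ni o$. Such a space may contain arbitrarily long tubes, so it need not satisfy any uniform inequality beyond the one-dimensional one.

C. Thomassen \cite{Th} proved that the anchored inequality with $d>2$ makes a graph transient, and estimates of resistances and exit times were obtained in \cite{LMS,DR}. I. Benjamini, R. Lyons and O. Schramm \cite{BLS} proposed anchored inequalities as a substitute for uniform ones that survives random perturbations. For $d=\infty$, B. Vir\'ag \cite{Vir} showed that the return probability on a graph of bounded degree is at most $\exp(-cn^{1/3})$. For finite $d$, the question whether the anchored inequality alone gives the decay $n^{-d/2}$ has, to our knowledge, remained open (see the discussions in \cite{Pete,MO}). The known bounds for percolation clusters and degenerate environments \cite{MR,Bar,Pete,MO} use further information on sets that do not contain $o$.

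Our main result, Theorem \ref{main}, answers the question affirmatively. For every real $d>1$, on manifolds of bounded geometry and graphs of bounded degree, the anchored inequality implies
\begin{equation}\label{diag}
p_t(o,o)\leq Ct^{-d/2}\quad\text{for all }t\geq1.
\end{equation}
The stronger bound $\sup_yp_t(o,y)\leq Ct^{-d/2}$ is false in general, and for $d>3$ we locate the transition between the two. Set
\begin{equation}\label{gamma}
q_*=\frac{d(d-1)}{d-2},\qquad \gamma=d-2+\frac2d+\frac1p ,
\end{equation}
so that $d/p<\gamma$ if and only if $q<q_*$. By Theorem \ref{Lq}, the norm $\|p_t(o,\cdot)\|_q$ is at most $Ct^{-d/(2p)}$ when $q<q_*$, and at most $t^{-\gamma/2}$ times a logarithmic factor otherwise. It follows (Theorem \ref{capthm}) that $C_{\alpha,p}$ is non-trivial whenever
\[
\alpha<\min\{d/p,\ \gamma\}.
\]
For integer $d\geq4$ this range cannot be enlarged (Example \ref{fingers}). Moreover, for $d>4$ the bound \eqref{diag} fails on graphs of unbounded degree (Example \ref{degree}).

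For $d<4$, the bound \eqref{diag} follows from the $L^2$ norm of the resolvent kernel, whose level sets are anchored. This argument stops at $d=4$, the critical dimension for biparabolicity. From there on one has to deal with \emph{traps}, that is, sets away from $o$ that violate the isoperimetric inequality. For random conductances, traps are known to slow down the decay in high dimensions \cite{BBHK}. Under \eqref{anchored}, a trap at distance $r$ from $o$ can hold the process for a time $r^{2d/(d-1)}$, which exceeds the diffusive time $r^2$, so traps cannot be ignored.

We reduce the problem to bounding the integral of $g^q$ over the traps, and we bound it by counting them. An Agmon-type estimate \cite{Ag} shows that every trap meeting a superlevel set of $g$ is close to a large part of that set. If there were many traps, many of them would therefore be close to one point. Joining these to each other and to $o$ would contradict the anchored inequality. Our definition of a trap and Lemma \ref{cheeger} adapt the isolated cores of \cite{Vir}. The main new step is the count in Proposition \ref{count}.

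Section \ref{sec_setting} fixes a setting that covers both manifolds and graphs. In Section \ref{sec_level} we estimate the level sets of the Green function, and in Section \ref{sec_traps} we count the traps. The heat kernel bounds are proved in Section \ref{sec_heat}. Section \ref{sec_cap} contains the application to capacities and the examples.

\section{Anchored isoperimetric inequalities}\label{sec_setting}

Throughout the paper, $M$ is a space of one of the following two kinds.
\begin{itemize}
\item[(M)] A complete, connected, non-compact Riemannian manifold of \emph{bounded geometry}: the Ricci curvature is bounded below, and the volumes of unit balls are bounded away from zero. Here $\mu$ is the Riemannian measure, $\Delta$ is the Laplace--Beltrami operator and $\E(f)=\int|\nabla f|^2d\mu$.
\item[(G)] The vertex set of an infinite connected graph of bounded degree. Here $\mu(\{x\})=\deg x$, $\Delta f(x)=(\deg x)^{-1}\sum_{y\sim x}(f(y)-f(x))$, and $\E(f)=\sum_{xy}(f(x)-f(y))^2$, the sum being over edges.
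\end{itemize}
We write $p_t(x,y)$ for the kernel of $P_t=e^{t\Delta}$ with respect to $\mu$. For a set $S$ of vertices of a graph, $|S|$ is its cardinality and $\partial S$ is the set of edges with exactly one end in $S$.

\begin{definition}
Let $d>1$ be a real number and let $o\in M$. We say that $M$ satisfies $(A_d)$ if, for some $c>0$, inequality \eqref{anchored} holds in case (M), and $|\partial S|\geq c|S|^{1-1/d}$ holds for all finite connected $S\ni o$ in case (G).
\end{definition}

The number $d$ need not be the topological dimension. We use $\mu(\partial_1\Omega)$ rather than the area of $\partial\Omega$ because, in dimension at least three, any domain can be joined to $o$ by a tube of negligible area.

We attach to $M$ a graph $X\ni o$ and sets $B_x\subset M$, $x\in X$ (cf. \cite{Ka}). In case (G), let $X=M$ and $B_x=\{x\}$. In case (M), let $X$ be a maximal $1$-separated set containing $o$, let $B_x=B(x,2)$, and join $x$ and $y$ when $0<\dist(x,y)<4$. Denote by $\bar f(x)$ the mean of $f$ over $B_x$, and put $\E_X(F)=\sum_{xy}(F(x)-F(y))^2$.

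We shall use the following facts. They are immediate in case (G). In case (M) they follow from volume comparison and the local Poincar\'e and Harnack inequalities (see \cite{LY,SC}).
\begin{itemize}
\item[i)] The graph $X$ is infinite and connected, and its degrees are at most some $N$. The sets $B_x$ cover $M$ with bounded multiplicity, and $\mu(B_x)\asymp1$. If $B_x$ meets $B_y$, then $x=y$ or $x\sim y$.
\item[ii)] For every $f$ of finite energy,
\begin{equation}\label{poincare}
\E_X(\bar f)+\sum_{x\in X}\int_{B_x}|f-\bar f(x)|^2d\mu\leq C\,\E(f).
\end{equation}
\item[iii)] If $w>0$ and $|\Delta w|\leq aw$ on $M$, then $\sup_{B_x\cup B_y}w\leq C_a\inf_{B_x\cup B_y}w$ for all $x\sim y$.
\item[iv)] For every bounded set $E\subset M$ there is $C_E$ such that
\begin{equation}\label{PH}
p_t(z,y)\leq C_E\,p_{t+1}(z',y)\quad\text{for }z,z'\in E,\ y\in M,\ t\geq1.
\end{equation}
\end{itemize}

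\begin{lemma}
If $M$ satisfies $(A_d)$, there is $0<\kappa\leq1$ such that
\begin{equation}\label{net}
|\partial S|\geq\kappa|S|^{1-1/d}\quad\text{for all finite connected }S\subset X\text{ containing }o.
\end{equation}
\end{lemma}
\begin{proof}
Only case (M) needs an argument. The open set $\Omega=\bigcup_{x\in S}B_x$ is connected, and $\mu(\Omega)\geq c|S|$. A point of $\partial\Omega$ is at distance $2$ from some $x\in S$, and at distance less than $1$ from some $y\in X$. Then $y\notin S$ and $xy\in\partial S$. Hence $\partial_1\Omega$ is covered by at most $|\partial S|$ of the balls $B_y$.
\end{proof}

In Sections \ref{sec_level}--\ref{sec_heat} we assume $(A_d)$. The letters $c,C$ denote positive constants that may depend on $M$, $o$, $d$ and the H\"older conjugate exponents $p,q$. Any other dependence is indicated.

\section{Level sets of the Green function}\label{sec_level}

Let $\varphi=\mathbf 1_{B_o}/\mu(B_o)$. For $0<\lambda\leq1$ and $s>0$ define
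\[
g_\lambda=(\lambda-\Delta)^{-1}\varphi=\int_0^\infty e^{-\lambda t}P_t\varphi\,dt,\qquad W_s=\Big\{x\in X\colon\sup_{B_x}g_\lambda>s\Big\}.
\]
All the estimates below are uniform in $\lambda$. Since $\varphi\leq Cg_1\leq Cg_\lambda$, we have $|\Delta g_\lambda|\leq Cg_\lambda$. So there is a constant $H\geq1$ with
\begin{equation}\label{harnack}
\sup_{B_x\cup B_y}g_\lambda\leq H\inf_{B_x\cup B_y}g_\lambda\quad\text{for all }x\sim y.
\end{equation}
Together with $\int g_\lambda\,d\mu\leq1/\lambda$, this gives
\begin{equation}\label{weak1}
|W_s|\leq\frac C{\lambda s}.
\end{equation}
In particular, $\{g_\lambda>s\}$ is bounded. As $g_\lambda$ is subharmonic off $B_o$, the maximum principle shows that each component of $\{g_\lambda>s\}$ meets $B_o$. Therefore $W_s$, if it is not empty, is connected and contains $o$. Finally,
\begin{equation}\label{energy}
\E(g_\lambda\wedge s)\leq\E(g_\lambda,g_\lambda\wedge s)\leq\int\varphi\,(g_\lambda\wedge s)\,d\mu\leq s.
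\end{equation}

The next lemma is a resolvent version of the classical level set estimate for Green functions (cf. \cite{G99,DR}). Put $\nu=d/(d-2)$ if $d>2$, and $\nu=3$ if $d\leq2$.

\begin{lemma}\label{level}
For $1<q<\nu$ we have $\|\lambda g_\lambda\|_q\leq C\lambda^{d/(2p)}$. If $d>2$, then moreover
\begin{equation}\label{weak}
|W_s|\leq Cs^{-d/(d-2)}\quad\text{for all }s>0,\qquad\text{and}\qquad g_\lambda\leq C.
\end{equation}
\end{lemma}
\begin{proof}
Let $b=2H$. We first show that
\begin{equation}\label{recur}
|W_{bs}|^{1-1/d}\leq C\big(|W_s|/s\big)^{1/2}.
\end{equation}
We may assume $W_{bs}\neq\emptyset$. For $s<\tau<2s$, inequality \eqref{harnack} gives $W_{bs}\subset\{\bar g_\lambda>\tau\}\subset W_s$. Apply \eqref{net} to the component of $\{\bar g_\lambda>\tau\}$ containing $W_{bs}$, and integrate in $\tau$. We obtain
\[
\kappa s|W_{bs}|^{1-1/d}\leq\int_s^{2s}|\partial\{\bar g_\lambda>\tau\}|\,d\tau\leq\sum_{xy}|\bar g_\lambda(x)-\bar g_\lambda(y)|,
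\]
where the sum is over the edges with $\bar g_\lambda>s$ at one end and $\bar g_\lambda<2s$ at the other. There are at most $N|W_s|$ such edges, and for each of them $g_\lambda=g_\lambda\wedge bs$ on $B_x\cup B_y$. By the Cauchy--Schwarz inequality, \eqref{poincare} and \eqref{energy}, the sum is at most $C(s|W_s|)^{1/2}$. This proves \eqref{recur}.

For $j\in\mathbb Z$ let $s_j=b^j\lambda^{d/2-1}$ and $m_j=\lambda^{d/2}|W_{s_j}|$. Then \eqref{weak1} and \eqref{recur} become
\[
m_j\leq Cb^{-j},\qquad m_{j+1}\leq C(b^{-j}m_j)^{d/(2d-2)}.
\]
For $j\geq0$ the quantity $b^{-j}m_j$ is bounded, so the last exponent may be replaced by $\theta=\nu/(\nu+1)\leq d/(2d-2)$. The numbers $a_j=b^{\nu j}m_j$ then satisfy $a_{j+1}\leq Ca_j^\theta$ for $j\geq0$, and they are bounded because $\theta<1$. Hence
\[
m_j\leq C\min\{b^{-j},b^{-\nu j}\}\quad\text{for all }j\in\mathbb Z.
\]
If $d>2$, this gives the first bound in \eqref{weak}. The second follows, since $W_s$ is then empty for large $s$. For any $d>1$ and $1<q<\nu$,
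\[
\int(\lambda g_\lambda)^qd\mu\leq C\sum_j(\lambda s_j)^q|W_{s_j}|=C\lambda^{(q-1)d/2}\sum_jb^{qj}m_j\leq C\lambda^{(q-1)d/2}.\qedhere
\]
\end{proof}

\section{Traps}\label{sec_traps}

For $R\geq1$ and a finite set $S\subset X$, let
\[
\Phi_R(S)=|\partial S|-|S|/R.
\]

\begin{definition}
A finite set $A\subset X$ is an \emph{$R$-core} if $\Phi_R(A)\leq\Phi_R(A')$ for all $A'\subset A$. An \emph{$R$-trap} is a non-empty connected $R$-core with at most $(\kappa R/2)^d$ vertices. The \emph{$R$-length} of a path in $X$ is the number of its vertices that belong to no $R$-trap.
\end{definition}

It is clear from the definition that the components of an $R$-core are $R$-cores, and that an $R$-core is an $R'$-core for $R'\leq R$. The inequality $|\partial(S\cup A)|+|\partial(S\cap A)|\leq|\partial S|+|\partial A|$ shows that
\begin{equation}\label{add}
\Phi_R(S\cup A)\leq\Phi_R(S)\quad\text{for every $R$-core $A$ and every finite $S$}.
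\end{equation}
Comparing an $R$-trap $I$ with the empty set, we also get
\begin{equation}\label{trap}
1\leq|\partial I|\leq|I|/R\leq\frac\kappa2|I|^{1-1/d}.
\end{equation}
Thus $|I|\geq R$, and $o\notin I$ by \eqref{net}.

We begin with a Faber--Krahn inequality that holds outside the traps.

\begin{lemma}\label{cheeger}
Let $R\geq1$ and $U\subset X$, with $|U|\leq(\kappa R/2)^d$. There is a set $A\subset U$, whose components are $R$-traps, such that for every compactly supported Lipschitz function $f$ on $M$,
\begin{equation}\label{FK}
\sum_{x\notin A}\int_{B_x}f^2d\mu\leq CR^2\Big(\E(f)+\sum_{x\notin U}\bar f(x)^2\Big).
\end{equation}
\end{lemma}
\begin{proof}
Let $A$ minimize $\Phi_R$ among the subsets of $U$. Its components are $R$-traps. If $S\subset U\setminus A$, minimality gives $|S|/R\leq|\partial(A\cup S)|-|\partial A|$. The right hand side is at most the number of edges of $\partial S$ with no end in $A$.

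Let $F=\bar f\,\mathbf 1_U$. Apply the last observation to $S=\{F^2>\tau\}\setminus A$ and integrate over $\tau>0$:
\[
\frac1R\sum_{x\notin A}F(x)^2\leq\sum_{xy\colon x,y\notin A}|F(x)^2-F(y)^2|\leq\E_X(F)^{1/2}\Big(2N\sum_{x\notin A}F(x)^2\Big)^{1/2}.
\]
So $\sum_{x\notin A}F(x)^2\leq2NR^2\E_X(F)$. Since $\E_X(F)\leq2\E_X(\bar f)+C\sum_{x\notin U}\bar f(x)^2$, inequality \eqref{FK} follows from \eqref{poincare}.
\end{proof}

The anchored inequality limits the total size of the traps that can be joined to $o$ using few other vertices.

\begin{lemma}\label{chain}
There is a constant $C_1\geq1$ with the following property. Let $D\geq1$ and $R\geq C_1D^{1/(d-1)}$. Suppose that a finite connected set $S\ni o$ is a union of at most $D$ single vertices and of sets each of which is an $R'$-trap for some $R'\geq R$. Then $|S|\leq C_1D^{d/(d-1)}$.
\end{lemma}
\begin{proof}
Put $v=(4ND/\kappa)^{d/(d-1)}$. Choose $C_1$ so large that $v\leq C_1D^{d/(d-1)}$ and $2v\leq(\kappa R/2)^d$. Order the pieces of $S$, starting with $\{o\}$, in such a way that all the partial unions $S_k$ are connected. Adding a vertex increases $\Phi_R$ by at most $N$, and by \eqref{add} adding a trap does not increase it. Hence $\Phi_R(S_k)\leq ND$ for all $k$.

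We prove by induction that $|\partial S_k|\leq2ND$, which by \eqref{net} implies $|S_k|\leq v$. The case $k=1$ is clear. Let $S_{k+1}=S_k\cup I$. If $I$ is a trap, then \eqref{net} and \eqref{trap} give
\[
\kappa|I|^{1-1/d}\leq|\partial S_{k+1}|\leq2ND+\frac\kappa2|I|^{1-1/d},
\]
so that $|I|\leq v$. This is also true if $I$ is a single vertex. Therefore $|S_{k+1}|\leq2v\leq(\kappa R/2)^d$, and
\[
|S_{k+1}|/R\leq\frac\kappa2|S_{k+1}|^{1-1/d}\leq\frac12|\partial S_{k+1}|.
\]
We conclude that $|\partial S_{k+1}|\leq2\Phi_R(S_{k+1})\leq2ND$.
\end{proof}

Next we use the equation satisfied by $g_\lambda$ to produce paths of small $R$-length.

\begin{lemma}\label{agmon}
Let $d>2$, $s>0$ and $R\geq1$. Let $Z\subset X$ contain $o$ and satisfy $|W_s\setminus Z|\leq(\kappa R/2)^d$. Then every $y\in W_{2Hs}$ is joined to $Z$ by a path of $R$-length at most $CR\log(2+1/s)$.
\end{lemma}
\begin{proof}
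Let $A$ be given by Lemma \ref{cheeger} for $U=W_s\setminus Z$. Let $\delta(x)$ be the least number of vertices outside $A$ on a path from $Z$ to $x$. It is enough to estimate $\delta(y)$. We have $\delta=1$ on $Z$. Across an edge $\delta$ changes by at most $1$, and it does not change if both ends are in $A$.

In case (M), take a partition of unity $\chi_x$ supported in $\overline B(x,3/2)$, with uniformly bounded gradients. In case (G), let $\chi_x=\mathbf 1_{\{x\}}$. For $0<\varepsilon\leq1$ define
\[
\psi=\frac\varepsilon R\sum_x\delta(x)\chi_x,\qquad h=(g_\lambda-s)_+,\qquad f=he^\psi.
\]
Then $|\psi-\varepsilon\delta(x)/R|\leq1$ on $B_x$, and $f$ vanishes on $B_x$ for $x\notin W_s$. Since $g_\lambda\leq C$, it follows that
\begin{equation}\label{source}
\E(h,he^{2\psi})\leq\E(g_\lambda,he^{2\psi})\leq\int\varphi he^{2\psi}d\mu\leq C,\qquad\sum_{x\notin U}\bar f(x)^2\leq C|W_s|.
\end{equation}

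We claim that
\begin{equation}\label{comm}
\E(f)-\E(h,he^{2\psi})\leq\frac{C\varepsilon^2}{R^2}\Big(\sum_{x\notin A}\int_{B_x}f^2d\mu+\E(f)\Big).
\end{equation}
In case (M), the left hand side equals $\int f^2|\nabla\psi|^2d\mu$. Here $|\nabla\psi|\leq C\varepsilon/R$, and $\nabla\psi=0$ outside $\bigcup_{x\notin A}B_x$, which gives the claim. In case (G), the left hand side equals
\[
\sum_{xx'}4f(x)f(x')\sinh^2\frac{\psi(x)-\psi(x')}2.
\]
Only the edges with an end $x\notin A$ contribute, and the claim follows from $f(x)f(x')\leq2f(x)^2+(f(x)-f(x'))^2$.

By \eqref{FK}, \eqref{source} and \eqref{comm}, $\E(f)\leq C+C\varepsilon^2(\E(f)+|W_s|)$. Fixing a small $\varepsilon$, we get $\E(f)\leq C|W_s|$. The vertex $y$ is joined to $X\setminus W_s$, where $\bar f=0$, by a path with at most $|W_s|$ edges. Hence
\[
\bar f(y)^2\leq|W_s|\,\E_X(\bar f)\leq C|W_s|^2.
\]
On the other hand, $h\geq s$ on $B_y$ by \eqref{harnack}. Using \eqref{weak} we obtain $se^{\varepsilon\delta(y)/R}\leq Cs^{-d/(d-2)}$, which is the required bound.
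\end{proof}

For the rest of this section let $d>3$. By \eqref{weak} we can fix $C_0$ such that
\begin{equation}\label{srho}
s(\rho):=C_0\rho^{2-d}\quad\text{satisfies}\quad|W_{s(\rho)}|\leq(\kappa\rho/2)^d\quad\text{for all }\rho\geq1.
\end{equation}
We set $U_\rho=W_{2Hs(\rho)}$. These sets increase with $\rho$, and they play the role of balls of radius $\rho$.

\begin{proposition}\label{count}
There are constants $C_2$ and $L_0$ with the following property. Let $L\geq L_0$ and $\sqrt L\leq\rho\leq L$, and put $V(\rho)=C_2(\rho\log L)^{d/(d-1)}$. If $\mathcal I$ is a family of pairwise disjoint $L$-traps that meet $U_\rho$, then
\[
\sum_{I\in\mathcal I}|I|\leq CL^{-d}\,V(\rho)^{d+1}.
\]
If $V(\rho)<L$, the family is empty.
\end{proposition}
\begin{proof}
Write $s=s(\rho)$. Fix $C_3\geq1$ such that the bound of Lemma \ref{agmon} is at most $C_3R\log L$ for all the values of $s$ under consideration. Put $D=C_3\rho\log L$, and define $C_2$ so that
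\[
V=V(\rho)=C_1(2D)^{d/(d-1)}.
\]
Since $\rho L/V\asymp L/(D^{1/(d-1)}\log L)$, $D\leq C_3L\log L$ and $d>3$, we have for large $L$
\begin{equation}\label{large}
\min\Big\{\rho,\frac{\rho L}{2V}\Big\}\geq C_1(2D)^{1/(d-1)}.
\end{equation}

For each $I\in\mathcal I$ choose $y_I\in I\cap U_\rho$. Lemma \ref{agmon} with $Z=\{o\}$ gives a path $\pi_I$ from $y_I$ to $o$ of $\rho$-length at most $D$. Cover each vertex of $\pi_I$ that lies in a $\rho$-trap by one such trap, and add $I$. Applying Lemma \ref{chain} to the resulting set, and recalling \eqref{trap}, we get $L\leq|I|\leq V$. This proves the last assertion.

Now fix $v=2^jL\leq V$, with $j\geq0$, and let $\mathcal I_v$ consist of the traps with $v\leq|I|<2v$. Put
\[
m=\lfloor V/v\rfloor+1\leq2V/v,\qquad R=\rho/m.
\]
By \eqref{large}, $R\geq C_1(2D)^{1/(d-1)}$. For $I\in\mathcal I_v$, let $Q_I$ be the set of vertices joined to $y_I$ by a path of $R$-length at most $D/m=C_3R\log L$. These sets have two properties.

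\emph{Either $o\in Q_I$, or $|Q_I\cap W_s|>(\kappa R/2)^d$.} Otherwise Lemma \ref{agmon} applies to $Z=X\setminus Q_I$. It joins $y_I$ to $Z$ by a path of $R$-length at most $D/m$, contrary to the definition of $Q_I$.

\emph{No vertex belongs to $m$ of the sets $Q_I$.} Suppose that $z\in Q_{I_1}\cap\dots\cap Q_{I_m}$. Take the traps $I_1,\dots,I_m$, the $m$ paths joining $y_{I_k}$ to $z$, and the path $\pi_{I_1}$. Add traps covering those vertices of the paths that are not counted in their $R$-length or $\rho$-length, respectively. The union $S$ is connected and contains $o$. It consists of at most $2D$ single vertices, and of $R$-traps, $\rho$-traps and $L$-traps. Lemma \ref{chain} gives $|S|\leq V$, whereas $|S|\geq mv>V$.

The two properties and \eqref{srho} yield
\[
\#\mathcal I_v\leq m+\frac{m|W_s|}{(\kappa R/2)^d}\leq m+m^{d+1}.
\]
So the traps in $\mathcal I_v$ have total size at most $Cv^{-d}V^{d+1}$. It remains to sum over $j$.
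\end{proof}

\begin{corollary}\label{integral}
Let $1<q<\infty$ and let $L$ be large. If the components of $A\subset U_L$ are $L$-traps, then, with $\gamma$ as in \eqref{gamma},
\[
L^{-2}\Big(\sum_{x\in A}\int_{B_x}g_\lambda^q\,d\mu\Big)^{1/q}\leq CL^{-d/p}+CL^{-\gamma}(\log L)^C.
\]
\end{corollary}
\begin{proof}
Let $\rho_k=2^{-k}L$, and let $n$ be the first index with $V(\rho_n)<L$. Then $\rho_n\asymp L^{1-1/d}/\log L$, which exceeds $\sqrt L$. By Proposition \ref{count}, $A$ does not meet $U_{\rho_n}$. Thus each $x\in A$ lies in $U_{\rho_k}\setminus U_{\rho_{k+1}}$ for some $k<n$, and then $g_\lambda\leq C\rho_k^{2-d}$ on $B_x$. Using the proposition again,
\[
\sum_{x\in A}\int_{B_x}g_\lambda^q\,d\mu\leq C\sum_{k=0}^{n}\rho_k^{-q(d-2)}L^{-d}\,V(\rho_k)^{d+1}.
\]
The terms form a geometric progression, and there are at most $C\log L$ of them. Up to powers of $\log L$, the first and the last are
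\[
L^{\frac{2d}{d-1}-q(d-2)}\qquad\text{and}\qquad L^{1-q(d-1)(d-2)/d}=L^{q(2-\gamma)}.
\]
As $d>3$, the first exponent is strictly less than $d-q(d-2)=q(2-d/p)$.
\end{proof}

\section{Upper bounds for the heat kernel}\label{sec_heat}

We first estimate the $L^q$ norms. Recall that $q_*$ and $\gamma$ are defined in \eqref{gamma}.

\begin{theorem}\label{Lq}
Let $M$ satisfy $(A_d)$. If $d>3$ and $1<q<q_*$, or if $1<d\leq3$ and $1<q\leq2$, then
\[
\|p_t(o,\cdot)\|_q\leq Ct^{-d/(2p)}\quad\text{for }t\geq1.
\]
If $d>3$ and $q_*\leq q<\infty$, then $\|p_t(o,\cdot)\|_q\leq Ct^{-\gamma/2}(\log t)^C$ for $t\geq2$.
\end{theorem}
\begin{proof}
Since $\|p_t(o,\cdot)\|_1\leq1$, by interpolation we may assume $q\geq2$. By \eqref{PH}, $p_t(o,\cdot)\leq CP_{t+1}\varphi$, so it is enough to estimate the bounded, non-increasing function $Y(t)=\|P_t\varphi\|_q$. Put
\[
\Theta(t)=\begin{cases}t^{-d/(2p)}&\text{if }d\leq3,\\ t^{-d/(2p)}+t^{-\gamma/2}(\log t)^C&\text{if }d>3,\end{cases}
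\]
with the exponent $C$ of Corollary \ref{integral}. We shall prove that, for all large $t$,
\begin{equation}\label{step}
Y(2t)\leq2^{-d}\,Y(t)+C\,\Theta(t).
\end{equation}
Since $\Theta(t)\leq2^{d/2}\Theta(2t)$, this implies that $Y/\Theta$ is bounded for large $t$. The theorem follows, because $d/p<\gamma$ exactly when $q<q_*$.

For $0<\eta\leq1$ consider the time average
\[
u=\frac1{\eta t}\int_{2t}^{(2+\eta)t}P_\tau\varphi\,d\tau.
\]
With $\lambda=1/t$ and $\beta=e^3/(\eta t)$, we have
\begin{equation}\label{dom}
0\leq u\leq\beta g_\lambda,\qquad\|u\|_1\leq1,\qquad\|u\|_q\leq Y(t).
\end{equation}
A symmetric Markov semigroup satisfies $\|\Delta P_\tau\|_{L^q\to L^q}\leq C/\tau$ for $1<q<\infty$ and $\tau>0$ (see \cite[Ch.~III]{St}). Hence $\|\Delta P_\tau\varphi\|_q\leq CY(t)/t$ for $\tau\geq2t$, and so
\begin{equation}\label{analytic}
\|\Delta u\|_q\leq CY(t)/t,\qquad Y(2t)\leq\|u\|_q+C\eta Y(t).
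\end{equation}
We fix $\eta$ so that the last coefficient $C\eta$ is at most $2^{-d-1}$.

If $d\leq3$, then $q=2<\nu$. Lemma \ref{level} and \eqref{dom} give $\|u\|_q\leq Ct^{-d/(2p)}$, and \eqref{step} follows.

Let $d>3$. Put $L=\varepsilon\sqrt t$, where $\varepsilon>0$ will be chosen below and $t$ is large depending on $\varepsilon$. Let $s=2Hs(L)$, so that $W_s=U_L$. As in the Faber--Krahn method of \cite{G94}, we split $u=u\wedge\beta s+f$, where $f=(u-\beta s)_+$. By \eqref{dom},
\[
\|u\wedge\beta s\|_q\leq(\beta s)^{1/p}\leq C_\varepsilon t^{-d/(2p)},
\]
and $f$ vanishes on $B_x$ for all $x\notin U_L$. Moreover,
\[
\E(f^{q/2})\leq C\,\E(u,f^{q-1})\leq C\|\Delta u\|_q\|u\|_q^{q-1}\leq CY(t)^q/t.
\]
The first inequality is the chain rule in case (M). In case (G) it follows from $(a^{q/2}-b^{q/2})^2\leq C(a-b)(a^{q-1}-b^{q-1})$, valid for $a,b\geq0$.

Let $A$ be given by Lemma \ref{cheeger} for $U=U_L$ and $R=L$. Outside $A$ we apply \eqref{FK} to $f^{q/2}$. On $A$ we use $f\leq\beta g_\lambda$ and Corollary \ref{integral}. This yields
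\[
\|f\|_q^q\leq CL^2\E(f^{q/2})+\beta^q\sum_{x\in A}\int_{B_x}g_\lambda^q\,d\mu\leq C\varepsilon^2Y(t)^q+C_\varepsilon\Theta(t)^q.
\]
Thus $\|u\|_q\leq C\varepsilon^{2/q}Y(t)+C_\varepsilon\Theta(t)$. Choosing $\varepsilon$ with $C\varepsilon^{2/q}\leq2^{-d-1}$ and using \eqref{analytic}, we obtain \eqref{step}.
\end{proof}

The case $q=2$ is our main result.

\begin{theorem}\label{main}
Let $M$ be a complete, connected, non-compact manifold of bounded geometry, or an infinite connected graph of bounded degree. If $M$ satisfies $(A_d)$ at $o$ for some $d>1$, then
\[
p_t(o,o)\leq Ct^{-d/2}\quad\text{for all }t\geq1.
\]
On a graph, the simple random walk started at $o$ is at $o$ after $n\geq1$ steps with probability at most $Cn^{-d/2}$.
\end{theorem}
\begin{proof}
The first assertion follows from $p_{2t}(o,o)=\|p_t(o,\cdot)\|_2^2$ and Theorem \ref{Lq}, since $q_*>2$ when $d>3$.

Let $r_n$ be the $n$-step return probability. By the spectral theorem, $r_{2n}$ is non-increasing and $r_{2n+1}\leq r_{2n}$. A Poisson variable of mean $n$ is even and at most $2n$ with probability at least some $c>0$. Therefore
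\[
p_n(o,o)\deg o=\sum_{k\geq0}e^{-n}\frac{n^k}{k!}\,r_k\geq c\,r_{2n}.\qedhere
\]
\end{proof}

\section{Isoperimetric conditions for positive capacity}\label{sec_cap}

The next lemma is the analogue for $C_{\alpha,p}$ of the characterization of $L^p$-parabolicity in \cite{GPS}. It does not require $(A_d)$.

\begin{lemma}\label{dual}
Let $\alpha>0$ and $1<p<\infty$. If $G_\alpha\varphi\in L^q$, then $C_{\alpha,p}(K)>0$ for every compact set $K$ with $\mu(K)>0$. Otherwise $C_{\alpha,p}$ vanishes identically.
\end{lemma}
\begin{proof}
By \eqref{PH}, $P_t\mathbf 1_K\leq C_KP_{t+1}\varphi$ for $t\geq1$. So if $G_\alpha\varphi\in L^q$, then $G_\alpha\mathbf 1_K\in L^q$. Every $f$ admissible in \eqref{cap} satisfies
\[
\mu(K)\leq\int_KG_\alpha f\,d\mu\leq\|f\|_p\|G_\alpha\mathbf 1_K\|_q,
\]
which proves the first assertion.

If $G_\alpha\varphi\notin L^q$, there is $0\leq f\in L^p$ with $\int\varphi\,G_\alpha f\,d\mu=\int f\,G_\alpha\varphi\,d\mu=\infty$. The times $t\leq1$ contribute a finite amount to this integral, so \eqref{PH} gives $G_\alpha f\equiv\infty$. Then every positive multiple of $f$ is admissible.
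\end{proof}

\begin{theorem}\label{capthm}
Let $M$ satisfy $(A_d)$, and let $\alpha>0$ and $1<p<\infty$. Assume that $d>3$ and
\begin{equation}\label{range}
\alpha<\min\Big\{\frac dp,\ d-2+\frac2d+\frac1p\Big\},
\end{equation}
or that $d\leq3$, $p\geq2$ and $\alpha<d/p$. Then every compact set of positive measure has positive $C_{\alpha,p}$-capacity.
\end{theorem}
\begin{proof}
By Theorem \ref{Lq}, $\int_0^\infty t^{\alpha/2-1}\|P_t\varphi\|_q\,dt<\infty$. Hence $G_\alpha\varphi\in L^q$, and Lemma \ref{dual} applies.
\end{proof}

\begin{remark}
For $\alpha=2$, condition \eqref{range} reduces to $p<d/2$, and the conclusion is that $M$ is not $L^p$-parabolic. This case already follows from \eqref{weak}, for every $d>2$. The traps matter for the higher orders. For instance, by Theorem \ref{main} the $k$-th power of the Green operator is finite on $\varphi$ whenever $2k<d$. For $k=1$ and $k=2$ this says that $M$ is not parabolic and not biparabolic, respectively. For $k\geq3$ it is false without a bound on the local geometry, as Example \ref{degree} shows.
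\end{remark}

In $\mathbb R^d$ and $\mathbb Z^d$, the capacity $C_{\alpha,p}$ vanishes for $\alpha\geq d/p$. We now show that the second term in \eqref{range} is needed as well.

\begin{example}\label{fingers}
Let $d\geq4$ be an integer and let $L_j=4^{jd/(d-1)}$. For each $j\geq2$, replace the closed ball of radius $2$ about $4^je_1\in\mathbb R^d$ by a finger $T_j$, made of a fixed neck, the cylinder $\mathbb S^{d-1}\times[0,L_j]$ and a fixed cap. The resulting manifold $M$ has bounded geometry. Let $o=0$.

We first check $(A_d)$. Let $\Omega\ni o$ be bounded, open and connected, and put $b=\mu(\partial_1\Omega)$. If $\Omega$ meets no finger, the Euclidean isoperimetric inequality applies. Otherwise let $T_J$ be the last finger it meets. Then $\Omega$, and hence $\partial\Omega$, meets every hyperplane $\{x_1=r\}$ with $2\cdot4^{J-1}<r<3\cdot4^{J-1}$, so $b\geq c\,4^J$. The part of $\Omega$ inside the fingers thus has measure at most $CL_J\leq Cb^{d/(d-1)}$. By the Euclidean inequality, the rest has measure at most $C(b+J)^{d/(d-1)}\leq Cb^{d/(d-1)}$.

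Let $g=G_2\varphi$, which is finite by \eqref{weak}. It is positive and harmonic in the flat annulus $\{\frac32\,4^j<|x|<3\cdot4^j\}$, with unit flux through the spheres. Its mean over $\{|x|=2\cdot4^j\}$ is therefore at least $c\,4^{-j(d-2)}$. The Harnack inequality and the minimum principle give
\[
g\geq c\,4^{-j(d-2)}=cL_j^{-(d-1)(d-2)/d}\quad\text{on }T_j.
\]
Brownian motion started in the middle third of the cylinder stays in $T_j$ up to time $L_j^2$ with probability at least $c$. Hence, for $\alpha>2$,
\begin{equation}\label{pipe}
\|G_\alpha\varphi\|_{L^q(T_j)}=\|G_{\alpha-2}\,g\|_{L^q(T_j)}\geq c_\alpha L_j^{\alpha-2+1/q}\inf_{T_j}g.
\end{equation}
The right hand side is at least $c_\alpha L_j^{\alpha-\gamma}$.

If $q\geq q_*$, then $\gamma>2$, and we conclude that $G_\alpha\varphi\notin L^q$ for all $\alpha\geq\gamma$. By Lemma \ref{dual}, $C_{\alpha,p}$ vanishes identically. It also follows that the exponent $\gamma$ in Theorem \ref{Lq} cannot be increased. In particular, the bound $\sup_yp_t(o,y)\leq Ct^{-d/2}$ fails on $M$, since it would give the Euclidean rate for every $q$. The same argument applies to $\mathbb Z^d$ with a path of length $\lceil L_j\rceil$ attached at each $4^je_1$.
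\end{example}

Our last example shows that Theorem \ref{main} requires a bound on the local geometry as soon as $d>4$.

\begin{example}\label{degree}
Let $d>4$ and $o=0$. For each integer $r\geq1$, join $r-1$ to $r$ by $\lceil r^{d-1}\rceil$ parallel edges. Attach a path $T_j$ of length $L_j=\lceil2^{jd}\rceil$ at each vertex $2^j$. If $S\ni o$ is finite and connected and $r$ is its largest integer, then $|\partial S|\geq(r+1)^{d-1}$ and $\mu(S)\leq C(r+1)^d$. So $|\partial S|\geq c\,\mu(S)^{1-1/d}$.

On $T_j$ the Green function equals $\sum_{r>2^j}\lceil r^{d-1}\rceil^{-1}\asymp L_j^{-1+2/d}$. As in \eqref{pipe}, it follows that $G_\alpha\varphi\notin L^2$ for $\alpha=\frac52-\frac2d$. By the spectral theorem this means that $\int_1^\infty t^{\alpha-1}p_t(o,o)\,dt=\infty$. Since $\alpha<\min\{d/2,3\}$, the bound \eqref{diag} fails, and the third power of the Green operator is infinite however large $d$ is.
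\end{example}

\end{document}
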